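\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{algorithm}[theorem]{Algorithm}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\cone}{\bar{\mathbf 1}}
\newcommand{\mL}{\mathbf L}
\newcommand{\mM}{\mathbf M}
\newcommand{\mI}{\mathbf I}
\newcommand{\mP}{\mathbf P}
\newcommand{\mT}{\mathbf T}
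\newcommand{\mF}{\mathbf F}
\newcommand{\mB}{\mathbf B}
\newcommand{\mX}{\mathbf X}
\newcommand{\mPi}{\mathbf \Pi}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\Gh}{\widehat\Gamma}
\newcommand{\tle}{\preceq_{\triangle}}
\newcommand{\Cay}{\mathsf{Cay}}
\newcommand{\SC}{\textup{\textsc{sparsest cut}}}
\DeclareMathOperator{\SDP}{SDP}
\DeclareMathOperator{\mrank}{mrank}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\sign}{sign}

\newcommand{\textCharacter}{Let $G$ be an Abelian Cayley graph of degree $d$ on $n$ vertices. Its sparsest character cut $Q$ satisfies
\[
\psi_G(Q)\le O(1+\log d_*)\cdot \SDP(G)\le O(1+\log d_*)\cdot\psi(G)\,.
\]
In particular, \SC\ has a deterministic polynomial-time $O(\log\log n)$-approximation on all Abelian Cayley graphs.}

\newcommand{\textEnumeration}{There is a deterministic algorithm that, given a regular graph $G$, $0<\eps\le 1/2$ and $B\ge1$, runs in time $n^{O(1)}\cdot(1/\eps)^{O(B)}$ and outputs a cut. If $\mrank_\tau(G)\le B$ for $\tau=64\,\psi(G)/\eps$, then this cut has density at most $(1+\eps)\psi(G)$.}

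\newcommand{\textStructure}{There is an absolute constant $C$ such that the following holds for every Abelian Cayley graph $G$ of degree $d$ and every $\tau\ge\psi(G)$.
\begin{enumerate}[(i)]
\item $\mrank_\tau(G)\le (C\tau/\psi(G))^d$.
\item For every $B\ge2$, either $\mrank_\tau(G)\le B$, or some character cut has density at most $C\tau\log(2+d_*/\log B)$.
\end{enumerate}}

\title{Sparsest cut on Abelian Cayley graphs of arbitrary degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
D'Orsi, Jones, Ruotolo, Vadhan and Zhang showed that uniform Sparsest Cut on a degree-$d$ Cayley graph of an Abelian group of size $n$ can be approximated within $1+\eps$ in time $n^{O(1)}\cdot\exp\{(d/\eps)^{O(d)}\}$. Once $d\ge\log n$ this is no faster than exhaustive search, and the best ratio known in polynomial time has been $O(\sqrt{\log n})$, as for general graphs.

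We give a polynomial-time $O(\log\log n)$-approximation for all Abelian Cayley graphs. In degree $d$ the ratio is also $O(\log d)$, improving on $O(\sqrt d)$. The algorithm tries the cuts defined by single characters, and the same bounds hold for the integrality gap of the Goemans--Linial relaxation.

We also give, for every $0<\delta\le1/2$, an $O(\log(1/\delta))$-approximation in time $n^{O(1)}\cdot\exp\{O(n^\delta)\}$, again with no restriction on the degree. This is the subexponential-time constant-factor algorithm that d'Orsi et al.\ asked for. Finally, we reduce the running time of their approximation scheme to $n^{O(1)}\cdot\exp\{(1/\eps)^{O(d)}\}$.
\end{abstract}

\tableofcontents

\section{Introduction}

The \SC\ problem asks for the worst bottleneck of a graph. We consider its uniform version on regular graphs, normalized as in \cite{DJRVZ}.

\begin{definition}[Sparsest Cut]
Let $G$ be a $d$-regular graph on $n$ vertices. A \emph{cut} is a nonempty proper subset $Q$ of the vertices, and its \emph{density} is
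\[
\psi_G(Q):=\frac nd\cdot\frac{|E(Q,\bar Q)|}{|Q|\,|\bar Q|}\,.
\]
The goal in \SC\ is to find a cut attaining $\psi(G):=\min_Q\psi_G(Q)$.
\end{definition}

For general graphs, Leighton and Rao \cite{LR} obtained the ratio $O(\log n)$. Arora, Rao and Vazirani \cite{ARV} obtained $O(\sqrt{\log n})$ by rounding the Goemans--Linial semidefinite relaxation, whose value we denote by $\SDP(G)$. Manurangsi and Trevisan \cite{MT} achieve ratio $O(r)$ in time $n^{O(1)}\exp\{n/2^{\Omega(r^2)}\}$, which is exponential for constant $r$. Two recent preprints announce that every constant factor is NP-hard, and that the integrality gap of the relaxation is $\sqrt{\log n}$ up to a power of $\log\log n$ \cite{OAIa,OAIb}. We study a class of graphs on which much more can be done.

\begin{definition}[Abelian Cayley graph]
Let $\Gamma$ be a finite Abelian group and let $S$ be a multiset of its elements in which $s$ and $-s$ always occur equally often. The graph $\Cay(\Gamma,S)$ on $\Gamma$ joins $x$ to $x+s$ for each $s\in S$. We write
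\[
n=|\Gamma|\,,\qquad d=|S|\,,\qquad d_*=\min\{d,\log n\}\,.
\]
\end{definition}

Trevisan asked whether these graphs admit a constant-factor approximation in polynomial time \cite{OT}. D'Orsi, Jones, Ruotolo, Vadhan and Zhang \cite{DJRVZ} conjectured that they do, and they singled out subexponential time as an intermediate goal. Earlier work falls into four groups.

\paragraph{Buser inequalities.}
An Abelian Cayley graph satisfies $\psi(G)\ge\Omega(\sqrt{\lambda_2/d})$, where $\lambda_2$ is the spectral gap \cite{KKRT,OT}. Thresholding a second eigenvector therefore gives an $O(\sqrt d)$-approximation. Oveis Gharan and Trevisan \cite{OT} proved the same bound on the integrality gap. Neither result improves on \cite{ARV} when $d\ge\log n$.

\paragraph{Eigenspace enumeration.}
If few eigenvalues are $O(\psi(G))$, one can search their eigenspace for an approximation to an optimal cut, and then repair it with a flow computation \cite{GS,AL}. The main theorem of \cite{DJRVZ} rests on the discovery that a much smaller eigenspace suffices for Abelian Cayley graphs.

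\begin{theorem}[\cite{DJRVZ}]\label{thm:old}
On Abelian Cayley graphs, \SC\ has a $(1+\eps)$-approximation running in time $n^{O(1)}\cdot\exp\{(d/\eps)^{O(d)}\}$.
\end{theorem}

For fixed $\eps$ this is polynomial when $d=o(\log\log n/\log\log\log n)$, and subexponential when $d=o(\log n/\log\log n)$.

\paragraph{Groups of small exponent.}
Suppose $\Gamma$ has exponent $q$. An embedding theorem of Austin, Naor and Valette \cite[Proposition 3.3]{ANV} implies that the integrality gap is $O(\log q)$. Direct algorithms with ratio $O(q)$ appear in \cite[Section 8]{DJRVZ} for $\Z_q^k$ with $q$ prime, and in the work of Stamoulis \cite{Sta} for all groups. Stamoulis also shows that the relaxation is exact for $q\le4$, and he gives instances with gap $16/15$. For cyclic groups $q=n$, so these bounds do not improve on \cite{ARV}.

\paragraph{Sparsification.}
Every Cayley graph is spectrally close to a weighted Cayley graph of polylogarithmic degree \cite{HLMPZ,BKLM}. For Abelian groups, Basu, Kothari, Meka and Tudose \cite{BKMT} reached the optimal degree $O(\log n)$, building on \cite{RR}. This is just the degree at which the bound $O(\sqrt d)$ and Theorem~\ref{thm:old} stop improving on what is known for all graphs.

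\subsection{Results}

We prove three algorithmic results.
\begin{enumerate}
\item In polynomial time, the ratio drops from $O(\sqrt{d_*})$ to $O(1+\log d_*)$. This is $O(\log\log n)$ in every degree.
\item A constant ratio is achievable in time $\exp\{O(n^\delta)\}$, for every fixed $\delta>0$ and in every degree.
\item In the running time of Theorem~\ref{thm:old}, the base $d/\eps$ can be replaced by $1/\eps$.
\end{enumerate}
The first two algorithms are given the group, as a product of cyclic groups, together with $S$. The third needs only the graph. All three are deterministic.

\subsubsection{Character Cuts}

A \emph{character cut} is a set $\{x\in\Gamma:\chi(x)\in H\}$, where $\chi$ is a nontrivial character of $\Gamma$ and $H$ is a half-open half of the unit circle. There are at most $2n^2$ of them, so the sparsest one can be found in polynomial time.

\begin{theorem}\label{thm:character}
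\textCharacter
\end{theorem}

The theorem also says that $\SDP(G)$ estimates $\psi(G)$ within a factor $O(\log\log n)$. This estimate can be computed without knowing the group.

\subsubsection{Faster Enumeration}

Theorem~\ref{thm:character} is one end of a trade-off between time and accuracy.

\begin{theorem}\label{thm:tradeoff}
For every $B\ge2$, \SC\ on Abelian Cayley graphs has an
\[
O\Bigl(\log\Bigl(2+\frac{d_*}{\log B}\Bigr)\Bigr)\text{-approximation running in time } n^{O(1)}\cdot 2^{O(B)}\,.
\]
In particular:
\begin{enumerate}[(i)]
\item for $0<\delta\le1/2$ and any degree, the ratio $O(\log(1/\delta))$ is achievable in time $n^{O(1)}\cdot\exp\{O(n^\delta)\}$;
\item for $d=O(\log\log n)$, a constant ratio is achievable in polynomial time.
\end{enumerate}
\end{theorem}

Part (i) supplies the subexponential algorithm asked for in \cite{DJRVZ}. For ratios close to $1$ we strengthen Theorem~\ref{thm:old} directly.

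\begin{theorem}\label{thm:scheme}
Let $0<\eps\le1/2$. Given only the adjacency matrix of an Abelian Cayley graph $G$ of degree $d$, one can find a cut $Q$ with $\psi_G(Q)\le(1+\eps)\psi(G)$ in time $n^{O(1)}\cdot\exp\{(1/\eps)^{O(d)}\}$.
\end{theorem}

This is a polynomial-time scheme for $d=o(\log\log n)$, and a subexponential-time scheme throughout the range $d=o(\log n)$.

\subsubsection{Metric Threshold Rank}

Theorems~\ref{thm:tradeoff} and~\ref{thm:scheme} also enumerate a subspace, but it need not be an eigenspace of $G$. It is found by a semidefinite program. For distinct vertices $a,b,c$, let $\mT_{abc}$ be the symmetric matrix with
\[
f^T\mT_{abc}f=(f(a)-f(b))^2+(f(b)-f(c))^2-(f(a)-f(c))^2\,.
\]
This form is nonnegative on indicator vectors. For symmetric matrices $\mB$ and $\mB'$, write $\mB\tle\mB'$ if $\mB+\sum\mu_{abc}\mT_{abc}\preceq\mB'$ for some coefficients $\mu_{abc}\ge0$.

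\begin{definition}[Metric threshold rank]\label{def:mrank}
For a regular graph $G$ with normalized Laplacian $\mL$, and for $\tau>0$, let
\[
\mrank_\tau(G):=\min\bigl\{\Tr\mM\ :\ 0\preceq\mM\preceq\mI\,,\ \ \tau(\mI-\mM)\tle\mL\bigr\}\,.
\]
\end{definition}

This quantity is nondecreasing in $\tau$, and it is at most the number of eigenvalues of $\mL$ in $[0,\tau]$. It is a variant of the spectral small-set expander flows of Arora, Ge and Sinop \cite{AGS}. The next theorem is the corresponding variant of their algorithm.

\begin{theorem}\label{thm:enumeration}
\textEnumeration
\end{theorem}

The new ingredient is a bound on this rank.

\begin{theorem}\label{thm:structure}
\textStructure
\end{theorem}

We do not settle the conjecture of \cite{DJRVZ}. A constant ratio in polynomial time remains open when $d$ grows faster than $\log\log n$. It would follow from a positive answer to the next question.

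\begin{question}
Is the sparsest character cut of every Abelian Cayley graph within a constant factor of optimal?
\end{question}

\subsection*{Organization}
Section~\ref{sec:techniques} outlines the arguments and their origins. Section~\ref{sec:prelim} fixes notation and states the one external theorem that we use. Section~\ref{sec:jumps} proves the comparison inequality behind all of our results, and Section~\ref{sec:character} derives Theorem~\ref{thm:character} from it. Theorem~\ref{thm:enumeration} is proved in Section~\ref{sec:enumeration}. Section~\ref{sec:short} proves Theorem~\ref{thm:structure} and then deduces Theorems~\ref{thm:tradeoff} and~\ref{thm:scheme}.

\section{Techniques}\label{sec:techniques}

For this overview, give each generator weight $w(s)=1/d$ and write $\chi(s)=e^{2\pi i\theta_s}$ with $|\theta_s|\le1/2$.

\subsubsection*{Character cuts (Theorem~\ref{thm:character}) and jumps of many lengths}

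The eigenvalue of $\chi$ is about $\sum_s w(s)\theta_s^2$, whereas a cut defined by $\chi$ costs about $\|\chi\|_w=\sum_s w(s)|\theta_s|$. We must close the gap between the square and the first power.

A jump by $ts$ is a path of $t$ edges, so it crosses any cut at most $t$ times as often as a step by $s$. We may therefore replace $s$ by its first $h$ multiples, with total weight about $w(s)/h$, without making any cut more expensive. This changes the term $\theta_s^2$ in the eigenvalue to about $\min\{1/h,\,h\theta_s^2\}$. When $h\approx1/|\theta_s|$, the new term is about $|\theta_s|$, as we want. Different characters need different values of $h$, so we average over powers of two and lose a factor equal to the number of values used.

Comparing $G$ with an auxiliary Cayley graph through triangle inequalities is the method of \cite{OT}, where the auxiliary graph is a power of $G$. Multiples of generators are used in \cite[Section 8]{DJRVZ} and in \cite{Sta}, and the latter also rounds characters to kernels and half circles. The closest antecedent is \cite{ANV}, which combines the same triangle inequality with the Fourier expansion and loses the logarithm of the exponent.

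Our observation is that the number of scales need not depend on the group. Let $\kappa$ be the least value of $\|\chi\|_w$ over nontrivial characters. We only have to certify that a sum of $d$ terms is $\Omega(\kappa)$. Terms below $\kappa/2d$ can be discarded, and terms above $\kappa$ can be truncated. This leaves $O(\log d)$ scales. Sparsification, which enters only the analysis, then replaces $d$ by $O(\log n)$.

\subsubsection*{Few short characters or a close pair (Theorem~\ref{thm:structure})}

To reduce the loss further, we certify less. Fix a parameter $m\le d$ and put $\rho=\tau/m$. We give equal weight to the $O(\log(2d/m))$ scales just below $\rho$. The scales above $\rho$ get geometrically decreasing weights, so together they cost only a constant factor. Let $\cA$ be the set of characters whose eigenvalue in the resulting graph is at most $\tau$. Its size bounds the metric threshold rank.

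For $\chi\in\cA$, round the vector $(w(s)\theta_s)_s$ to a grid of mesh $\rho$. The small scales show that the rounding error has $\ell_1$ norm $O(\tau\log(2d/m))$. The large scales show that the rounded vector has only $\exp\{O(m\log(2d/m))\}$ possible values. If $\cA$ is no larger than this, we enumerate its span. Otherwise two characters $\chi\ne\chi'$ round to the same point. Then $\chi\bar\chi'$ is a nontrivial character of small norm, and it gives a sparse cut.

Since we may assume $d=O(\log n)$, taking $m$ to be a small constant fraction of $d$ makes the number of grid points at most $n^\delta$ and keeps the loss constant. For Theorem~\ref{thm:scheme} we take $m=d$ and refine the grid until no two characters can share a cell.

\section{Preliminaries}\label{sec:prelim}

We write $\log$ for the binary logarithm and $\ln$ for the natural one. Graphs are undirected and regular, with loops and parallel edges allowed. We assume that $n\ge2$ and $d\le n^{O(1)}$. We also assume that $G$ is connected, since otherwise a component is an optimal cut.

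Let $\mL$ be the normalized Laplacian of $G$, let $\mP=\mI-\one\one^T/n$, and let $\cone_Q=\mP\one_Q$. The orthogonal projection onto a subspace $W$ is $\mPi_W$. For every cut $Q$,
\[
\|\cone_Q\|^2=\frac{|Q||\bar Q|}n\,,\qquad
\psi_G(Q)=\frac{\one_Q^T\mL\one_Q}{\|\cone_Q\|^2}=\frac{\cone_Q^T\mL\cone_Q}{\|\cone_Q\|^2}\,.
\]
Also $4/(nd)\le\psi(G)\le2$, because every cut contains an edge and a singleton has density at most $2$.

The Goemans--Linial relaxation is
\[
\SDP(G)=\min\bigl\{\langle\mL,\mX\rangle:\ \mX\succeq0,\ \ \langle\mP,\mX\rangle=1,\ \ \langle\mT_{abc},\mX\rangle\ge0\ \text{ for all distinct }a,b,c\bigr\}\,.
\]
Each cut gives the feasible point $\cone_Q\cone_Q^T/\|\cone_Q\|^2$, so $\SDP(G)\le\psi(G)$. The relation $\tle$ is transitive, is implied by $\preceq$, and is preserved under nonnegative linear combinations. Pairing its definition with a feasible $\mX$ gives the following.

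\begin{fact}\label{fact:dual}
If $\mB\tle\mL$, then $\cone_Q^T\mB\cone_Q\le\psi_G(Q)\|\cone_Q\|^2$ for every cut $Q$. If $\alpha\mP\tle\mL$, then $\SDP(G)\ge\alpha$.
\end{fact}

Let $\Gh$ be the group of characters of $\Gamma$, with identity $1$. Its $n$ elements form an orthogonal basis of $\mathbb C^\Gamma$. For $\chi\in\Gh$ and $s\in\Gamma$, define $\theta_s(\chi)\in(-1/2,1/2]$ by $\chi(s)=e^{2\pi i\theta_s(\chi)}$. If $\Lambda:\Gh\to\R$ satisfies $\Lambda(\bar\chi)=\Lambda(\chi)$, let $\mF[\Lambda]$ be the real symmetric matrix that multiplies each $\chi$ by $\Lambda(\chi)$. Then $\Lambda\le\Lambda'$ implies $\mF[\Lambda]\preceq\mF[\Lambda']$.

For $s\in\Gamma$, let $\mL_s$ be the symmetric matrix with
\[
f^T\mL_sf=\tfrac12\sum_{x\in\Gamma}(f(x)-f(x+s))^2\,.
\]
Its eigenvalue at $\chi$ is $1-\cos(2\pi\theta_s(\chi))$. A \emph{weight function} is a map $w:\Gamma\to\R_{\ge0}$ with $w(s)=w(-s)$, and we put $\mL_w=\sum_sw(s)\mL_s$. The normalized Laplacian of $\Cay(\Gamma,S)$ has this form, with $w(s)$ equal to the multiplicity of $s$ divided by $d$.

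\begin{theorem}[{\cite[Theorem 1.5]{BKMT}}]\label{thm:sparsifier}
For every weight function $u$ on an Abelian group of size $n$ and every $0<\eta<1$, there is a weight function $u'$ with support of size $O(\eta^{-2}\log n)$ such that $(1-\eta)\mL_u\preceq\mL_{u'}\preceq(1+\eta)\mL_u$.
\end{theorem}

Whenever $G$ is an Abelian Cayley graph, we fix a weight function $w$, with support of size $k$, such that
\begin{equation}\label{eq:w}
\tfrac12\mL\preceq\mL_w\preceq\mL\,,\qquad k\le d\,,\qquad k=O(d_*)\,.
\end{equation}
To get one, apply Theorem~\ref{thm:sparsifier} with $\eta=1/3$ and scale the result by $3/4$. If its support has more than $d$ elements, use the weights of $G$ itself. No algorithm below computes $w$. The bounds stated in terms of $d$ do not need Theorem~\ref{thm:sparsifier}, and for the ratio $O(\log\log n)$ any polylogarithmic bound on the support would do.

From now on, sums over $s$ range over the support of $w$. We define
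\[
z_s(\chi)=w(s)\,|\theta_s(\chi)|\,,\qquad
\|\chi\|_w=\sum_sz_s(\chi)\,,\qquad
\kappa=\min_{\chi\ne1}\|\chi\|_w\,.
\]

\section{Jumps along a generator}\label{sec:jumps}

For $r>0$, define the \emph{energy of $\chi$ at scale $r$} by
\[
\cE_r(\chi)=\sum_s\min\bigl\{r,\ z_s(\chi)^2/r\bigr\}\,.
\]
In this section we show that the Laplacian dominates the energy at each single scale.

\begin{proposition}\label{prop:scale}
For every $r>0$ we have $\mF[\cE_r]\tle2\mL$.
\end{proposition}

We treat one generator at a time.

\begin{lemma}\label{lem:generator}
For every $s\in\Gamma$ and every real $h>0$,
\[
\mF\bigl[\min\{1/h,\ h\theta_s^2\}\bigr]\tle2\mL_s\,.
\]
\end{lemma}

\begin{proof}
For vertices $x_0,\dots,x_t$, telescoping gives
\[
\sum_{i=1}^t(f(x_{i-1})-f(x_i))^2-(f(x_0)-f(x_t))^2=\sum_{i=2}^tf^T\mT_{x_0x_{i-1}x_i}f\,.
\]
Here we extend the definition of $\mT_{abc}$ to triples with a repeated vertex, for which it is positive semidefinite. Take $x_i=x_0+is$ and sum over $x_0\in\Gamma$. This shows that $\mL_{ts}\tle t\mL_s$ for every integer $t\ge1$. With $\ell=\max\{1,\lfloor h\rfloor\}$, it follows that
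\[
\mB:=\frac2{\ell(\ell+1)}\sum_{t=1}^\ell\mL_{ts}\ \tle\ \mL_s\,.
\]
It remains to bound the eigenvalues of $\mB$ from below.

Fix $\chi$ and put $\theta=|\theta_s(\chi)|$. The eigenvalue of $\mB$ at $\chi$ is $2\sigma/(\ell+1)$, where
\[
\sigma=\frac1\ell\sum_{t=1}^\ell(1-\cos2\pi t\theta)\,.
\]
We use the inequality $\sin\pi y\ge2y$ for $0\le y\le1/2$. If $\ell\theta\le1/2$, it gives $1-\cos2\pi t\theta\ge8t^2\theta^2$ for every $t\le\ell$, so $\sigma\ge\frac83\ell^2\theta^2$. If $\ell\theta>1/2$, then
\[
\sum_{t=1}^\ell\cos2\pi t\theta=\frac{\sin((2\ell+1)\pi\theta)}{2\sin\pi\theta}-\frac12\le\frac1{4\theta}<\frac\ell2\,,
\]
so $\sigma\ge1/2$. In both cases the eigenvalue is at least
\begin{equation}\label{eq:eigen}
\min\Bigl\{\frac1{\ell+1},\ \frac{4\ell^2\theta^2}{\ell+1}\Bigr\}\,.
\end{equation}
If $h\ge1$, then $\ell+1\le2h$ and $4\ell^2/(\ell+1)\ge\ell+1>h$. If $h<1$, then $\ell=1$ and \eqref{eq:eigen} equals $2\theta^2\ge h\theta^2$. Either way, \eqref{eq:eigen} is at least $\frac12\min\{1/h,h\theta^2\}$.
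\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:scale}]
Apply Lemma~\ref{lem:generator} to each $s$ with $h=w(s)/r$. For this choice,
\[
w(s)\min\{1/h,\ h\theta_s^2\}=\min\{r,\ z_s^2/r\}\,.
\]
Summing over $s$ gives $\mF[\cE_r]\tle2\mL_w\preceq2\mL$.
\end{proof}

A range of scales controls a truncated version of $\|\chi\|_w$.

\begin{lemma}\label{lem:dyadic}
For every $\rho>0$, every integer $J\ge0$ and every $\chi\in\Gh$,
\[
\sum_s\min\{z_s(\chi),\rho\}\ \le\ k\,2^{-J}\rho+2\sum_{j=0}^J\cE_{2^{-j}\rho}(\chi)\,.
\]
\end{lemma}

\begin{proof}
The terms with $z_s<2^{-J}\rho$ contribute at most $k2^{-J}\rho$ in total. For any other $s$, let $r$ be the largest of $\rho,\rho/2,\dots,2^{-J}\rho$ with $r\le z_s$. Then $\min\{z_s,\rho\}\le2r$, and $s$ contributes exactly $r$ to $\cE_r(\chi)$.
\end{proof}

\section{Character cuts}\label{sec:character}

\begin{theorem*}[Restatement of Theorem~\ref{thm:character}]
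\textCharacter
\end{theorem*}

We compare both the best character cut and $\SDP(G)$ with $\kappa$.

\begin{lemma}\label{lem:round}
Some character cut $Q$ satisfies $\psi_G(Q)\le9\kappa$. In particular, $\kappa\ge\psi(G)/9>0$.
\end{lemma}

\begin{proof}
Take $\chi\ne1$ with $\|\chi\|_w=\kappa$, and let $q\ge2$ be its order. Let $H$ be a uniformly random half-open half circle and put $Q=\chi^{-1}(H)$.

The character $\chi$ takes each $q$th root of unity equally often, and $H$ contains $\lfloor q/2\rfloor$ or $\lceil q/2\rceil$ of these roots. Hence $n/3\le|Q|\le2n/3$, and so $\|\cone_Q\|^2\ge2n/9$.

The set $Q$ separates $x$ from $x+s$ with probability $2|\theta_s(\chi)|$. The expectation of $\one_Q^T\mL_w\one_Q$ is therefore $n\kappa$. By \eqref{eq:w}, some choice of $H$ has $\one_Q^T\mL\one_Q\le2n\kappa$. This cut has density at most $9\kappa$.
\end{proof}

\begin{lemma}\label{lem:lower}
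$\SDP(G)\ge\dfrac{\kappa}{8(\log k+3)}$.
\end{lemma}

\begin{proof}
Let $\chi\ne1$. Since $\sum_sz_s(\chi)\ge\kappa$, we have $\sum_s\min\{z_s(\chi),\kappa\}\ge\kappa$. Apply Lemma~\ref{lem:dyadic} with $\rho=\kappa$ and $J=\lceil\log k\rceil+1$. Its first term is at most $\kappa/2$, so
\[
\sum_{j=0}^J\cE_{2^{-j}\kappa}(\chi)\ge\frac\kappa4\,.
\]
The matrix $\mP$ has eigenvalue $0$ at the trivial character and $1$ at all others. Proposition~\ref{prop:scale} now gives
\[
\frac\kappa4\,\mP\ \preceq\ \sum_{j=0}^J\mF[\cE_{2^{-j}\kappa}]\ \tle\ 2(J+1)\mL\,.
\]
The lemma follows from Fact~\ref{fact:dual}, as $J+1\le\log k+3$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:character}]
By the two lemmas, the sparsest character cut has density at most $72(\log k+3)\SDP(G)$, and $k=O(d_*)$. The algorithm lists the $n-1$ nontrivial characters. For each one it evaluates the at most $2n$ cuts obtained by rotating $H$, and it returns the sparsest cut seen.
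\end{proof}

\begin{remark}
The same algorithm also achieves the bound $O(\log q)$ implied by \cite{ANV} for groups of exponent $q$. Every nonzero $|\theta_s(\chi)|$ lies in $[1/q,1/2]$, so
\[
|\theta_s(\chi)|\le2\sum_{j=1}^{\lceil\log q\rceil}\min\{2^{-j},\,2^j\theta_s(\chi)^2\}\,.
\]
Lemma~\ref{lem:generator} then gives $\kappa\mP\tle4\lceil\log q\rceil\mL$, and Lemma~\ref{lem:round} applies as before.
\end{remark}

\section{Enumeration from a certificate}\label{sec:enumeration}

In this section $G$ is any connected regular graph.

\begin{theorem*}[Restatement of Theorem~\ref{thm:enumeration}]
\textEnumeration
\end{theorem*}

The algorithm follows the pattern of \cite{GS,AGS,DJRVZ}. It finds a subspace close to an optimal cut, searches the subspace, and improves each candidate.

\begin{lemma}\label{lem:subspace}
Let $\mM$ be feasible in Definition~\ref{def:mrank}, and let $W$ be the span of its eigenvectors with eigenvalue greater than $1/2$. Then $\dim W\le2\Tr\mM$, and every cut $Q$ satisfies
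\[
\|\cone_Q-\mPi_W\cone_Q\|^2\le\frac{2\psi_G(Q)}\tau\,\|\cone_Q\|^2\,.
\]
\end{lemma}

\begin{proof}
The dimension bound holds because $\mM\succeq0$. Since $\mM\preceq\mI$, we have $\mI-\mPi_W\preceq2(\mI-\mM)$. Hence $\frac\tau2(\mI-\mPi_W)\tle\mL$, and Fact~\ref{fact:dual} applies.
\end{proof}

For the improvement step we use the flow algorithm of Andersen and Lang \cite{AL}. We include a short analysis in terms of density.

\begin{lemma}\label{lem:improve}
Given a cut $A$, one can find in polynomial time a cut $\hat Q$ with the following property. If $0\le\eta<1$ and $Q^*$ is a cut with $|A\triangle Q^*|\le\eta\|\cone_{Q^*}\|^2$, then $\psi_G(\hat Q)\le\psi_G(Q^*)/(1-\eta)$.
\end{lemma}

\begin{proof}
Put $g(Q)=\langle\cone_A,\one_Q\rangle=|A\cap Q|-|A||Q|/n$. Let $\hat Q$ minimize $\one_Q^T\mL\one_Q/g(Q)$ over the sets with $g(Q)>0$, of which $A$ is one.

For $\alpha>0$, the optimal ratio is below $\alpha$ exactly when $\one_Q^T\mL\one_Q-\alpha g(Q)<0$ for some $Q$. Since $g$ is linear in $\one_Q$, minimizing this difference is a minimum $s$--$t$ cut problem. All ratios are fractions with polynomially bounded numerator and denominator. Binary search therefore finds $\hat Q$ exactly in polynomial time.

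Every $Q$ satisfies
\[
g(Q)\le\min\{|A|,|Q|\}\Bigl(1-\frac{\max\{|A|,|Q|\}}n\Bigr)\le|Q|\Bigl(1-\frac{|Q|}n\Bigr)=\|\cone_Q\|^2\,.
\]
On the other hand, the entries of $\cone_{Q^*}$ lie in $[-1,1]$, so
\[
g(Q^*)=\|\cone_{Q^*}\|^2+\langle\one_A-\one_{Q^*},\cone_{Q^*}\rangle\ge(1-\eta)\|\cone_{Q^*}\|^2\,.
\]
Combining the two bounds,
\[
\psi_G(\hat Q)\le\frac{\one_{\hat Q}^T\mL\one_{\hat Q}}{g(\hat Q)}\le\frac{\one_{Q^*}^T\mL\one_{Q^*}}{g(Q^*)}\le\frac{\psi_G(Q^*)}{1-\eta}\,.\qedhere
\]
\end{proof}

\begin{algorithm}\label{alg:main}
\mbox{}\\
\textbf{Input:} a regular graph $G$, $0<\eps\le1/2$ and $B\ge1$.\\
\textbf{Output:} a cut of $G$.

\smallskip\noindent For each power of two $\tau'\in[1/(nd),\,128/\eps]$:
\begin{enumerate}[(1)]
\item Find an optimal $\mM$ for $\mrank_{\tau'}(G)$. If $\Tr\mM>B$, go to the next $\tau'$.
\item Form the subspace $W$ of Lemma~\ref{lem:subspace}, and a $(\sqrt\eps/4)$-net of its unit ball inside $W$.
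\item For each net point $u$ and each cut of the form $A=\{x:u(x)>t\}$, run the algorithm of Lemma~\ref{lem:improve} on $A$.
\end{enumerate}
Return the sparsest cut found, or a singleton if none was found.
\end{algorithm}

\begin{remark}[Running time]\label{rem:time}
Step (1) is a semidefinite program in $\mM$ and the coefficients $\mu_{abc}$. Its feasible region is bounded, since taking traces gives $2\sum\mu_{abc}\le\Tr\mL\le n$. It can therefore be solved in polynomial time, up to an exponentially small error in the objective and the constraints. As usual, we ignore such errors here and in eigenvector computations.

In step (2), $D=\dim W\le2B$. For the net, take the points of norm at most $2$ in a cubic grid of mesh $\sqrt\eps/(4\sqrt D)$ in $W$. Comparing volumes shows that there are $O(1/\sqrt\eps)^D$ of them. Each point gives fewer than $n$ cuts in step (3). The total time is $n^{O(1)}\cdot(1/\eps)^{O(B)}$.
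\end{remark}

\begin{proof}[Proof of Theorem~\ref{thm:enumeration}]
Let $Q^*$ be an optimal cut and put $f=\cone_{Q^*}$. One of the values $\tau'$ lies in $[32\psi(G)/\eps,\,64\psi(G)/\eps]$. For this value $\mrank_{\tau'}(G)\le\mrank_\tau(G)\le B$, so steps (2) and (3) are carried out.

Lemma~\ref{lem:subspace} gives $\|f-\mPi_Wf\|^2\le\frac\eps{16}\|f\|^2$. Choose a net point $u$ within distance $\sqrt\eps/4$ of $\mPi_Wf/\|f\|$, and put $v=\|f\|\,u$. Since $v\in W$,
\[
\|f-v\|^2=\|f-\mPi_Wf\|^2+\|\mPi_Wf-v\|^2\le\frac\eps8\|f\|^2\,.
\]
Let $p=|Q^*|/n$ and $A=\{x:v(x)>1/2-p\}$. The vector $f$ equals $1-p$ on $Q^*$ and $-p$ elsewhere. Thus $|f(x)-v(x)|\ge1/2$ for each $x\in A\triangle Q^*$, and
\[
|A\triangle Q^*|\le4\|f-v\|^2\le\frac\eps2\|f\|^2\,.
\]
This is less than both $|Q^*|$ and $n-|Q^*|$, so $A$ is a cut, and it is tried in step (3). Lemma~\ref{lem:improve} turns it into a cut of density at most $\psi(G)/(1-\eps/2)\le(1+\eps)\psi(G)$.
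\end{proof}

\section{The short characters of Abelian Cayley graphs}\label{sec:short}

We return to Abelian Cayley graphs, with $w$ and $k$ as in \eqref{eq:w}.

\begin{theorem*}[Restatement of Theorem~\ref{thm:structure}]
\textStructure
\end{theorem*}

Both parts come from one construction. Fix $\tau>0$ and a real number $0<m\le k$, and set
\[
\rho=\frac\tau m\,,\qquad J=\Bigl\lceil\log\frac km\Bigr\rceil\,,\qquad\beta=1+\ln\frac km\,.
\]
Note that $\beta\ge1$ and $J+1\le2\beta$. Choose an integer $J'\ge0$ with $2^{J'}\rho\ge\max_sw(s)$. Define
\begin{equation}\label{eq:Lambda}
\Lambda=\frac1{4(J+1)}\sum_{j=0}^J\cE_{2^{-j}\rho}+\frac1{16}\sum_{j=0}^{J'}2^{-j/2}\,\cE_{2^j\rho}\,,
\qquad
\cA=\{\chi\in\Gh:\Lambda(\chi)\le\tau\}\,.
\end{equation}
We call the members of $\cA$ \emph{short}.

\begin{lemma}\label{lem:certificate}
$\mrank_\tau(G)\le|\cA|$.
\end{lemma}

\begin{proof}
The coefficients in \eqref{eq:Lambda} sum to at most $\frac14+\frac1{16}(1-2^{-1/2})^{-1}<\frac12$. Proposition~\ref{prop:scale} and $\mL\succeq0$ therefore give $\mF[\Lambda]\tle\mL$.

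The set $\cA$ is closed under conjugation, so $\mM=\mF[\one_\cA]$ is a real orthogonal projection of trace $|\cA|$. Since $\Lambda$ is nonnegative and exceeds $\tau$ outside $\cA$, we have $\tau(\mI-\mM)\preceq\mF[\Lambda]\tle\mL$.
\end{proof}

Next we round each character toward zero on a grid of mesh $\rho$. Define its \emph{label} $v(\chi)\in\Z^k$ and its \emph{remainder} $y(\chi)\in\R^k$ by
\[
v_s(\chi)=\sign(\theta_s(\chi))\,\bigl\lfloor z_s(\chi)/\rho\bigr\rfloor\,,\qquad
y_s(\chi)=w(s)\theta_s(\chi)-\rho\,v_s(\chi)\,.
\]
Then $|y_s(\chi)|<\rho$ and $|y_s(\chi)|\le z_s(\chi)$. The number $\theta_s(\chi\bar\chi')$ is a representative of least absolute value of $\theta_s(\chi)-\theta_s(\chi')$ modulo $1$. Consequently,
\begin{equation}\label{eq:collision}
v(\chi)=v(\chi')\quad\Longrightarrow\quad\|\chi\bar\chi'\|_w\le\|y(\chi)-y(\chi')\|_1\,.
\end{equation}
The first sum in \eqref{eq:Lambda} controls the remainders, and the second controls the labels.

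\begin{lemma}\label{lem:remainder}
Every $\chi\in\cA$ has $\|y(\chi)\|_1\le18\beta\tau$.
\end{lemma}

\begin{proof}
We have $k2^{-J}\rho\le m\rho=\tau$. By \eqref{eq:Lambda}, we also have $\sum_{j=0}^J\cE_{2^{-j}\rho}(\chi)\le4(J+1)\tau$. Lemma~\ref{lem:dyadic} now gives
\[
\|y(\chi)\|_1\le\sum_s\min\{z_s(\chi),\rho\}\le\tau+8(J+1)\tau\le9(J+1)\tau\le18\beta\tau\,.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:labels}
The characters in $\cA$ have at most $e^{27\beta m}$ distinct labels.
\end{lemma}

\begin{proof}
Let $\chi\in\cA$ and suppose $v_s(\chi)\ne0$. Then $j=\lfloor\log(z_s(\chi)/\rho)\rfloor$ lies between $0$ and $J'$. The contribution of $s$ to $2^{-j/2}\cE_{2^j\rho}(\chi)$ is
\[
2^{j/2}\rho\ \ge\ \rho\sqrt{|v_s(\chi)|/2}\,.
\]
Summing over $s$ and using $\Lambda(\chi)\le\tau=m\rho$, we obtain
\begin{equation}\label{eq:sqrt}
\sum_s\sqrt{|v_s(\chi)|}\le16\sqrt2\,m\le23m\,.
\end{equation}
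The number of integer vectors satisfying \eqref{eq:sqrt} is at most
\[
\sum_{v\in\Z^k}\exp\Bigl\{23\beta m-\beta\sum_s\sqrt{|v_s|}\Bigr\}
=e^{23\beta m}\Bigl(1+2\sum_{a\ge1}e^{-\beta\sqrt a}\Bigr)^k\,.
\]
For $a\ge1$ we have $e^{-\beta\sqrt a}\le e^{-(\beta-1)}e^{-\sqrt a}=\frac mk\,e^{-\sqrt a}$. Moreover, $\sum_{a\ge1}e^{-\sqrt a}\le\int_0^\infty e^{-\sqrt t}\,dt=2$. The count is thus at most $e^{23\beta m}(1+4m/k)^k\le e^{27\beta m}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:structure}]
(i) Take $m=k$, so that $\beta=1$ and $\rho=\tau/k$. Split $[-\rho,\rho)$ into $p=\lfloor2\tau/\kappa\rfloor+1$ intervals of equal length. Suppose that $\chi,\chi'\in\cA$ have the same label, and that $y_s(\chi)$ and $y_s(\chi')$ lie in the same interval for every $s$. By \eqref{eq:collision},
\[
\|\chi\bar\chi'\|_w\le k\cdot\frac{2\rho}p=\frac{2\tau}p<\kappa\,,
\]
so $\chi=\chi'$. Hence $|\cA|\le(e^{27}p)^k$ by Lemma~\ref{lem:labels}. Lemma~\ref{lem:round} gives $p\le18\tau/\psi(G)+1\le19\tau/\psi(G)$. Since $k\le d$, the claim follows from Lemma~\ref{lem:certificate}.

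(ii) Take $m=k/\xi$, where $\xi=\max\{1,(54k/\ln B)^2\}$. Then $\beta=1+\ln\xi\le2\sqrt\xi$, and so
\[
27\beta m\le\frac{54k}{\sqrt\xi}\le\ln B\,.
\]
By Lemma~\ref{lem:labels}, the short characters have at most $B$ labels.

If $|\cA|\le B$, then $\mrank_\tau(G)\le B$ by Lemma~\ref{lem:certificate}. Otherwise two distinct characters $\chi,\chi'\in\cA$ share a label. The character $\chi\bar\chi'$ is nontrivial, so \eqref{eq:collision} and Lemma~\ref{lem:remainder} give
\[
\kappa\le\|\chi\bar\chi'\|_w\le36\beta\tau\,.
\]
By Lemma~\ref{lem:round}, some character cut has density at most $324\beta\tau$. Finally, $\beta=O(\log(2+d_*/\log B))$ because $k=O(d_*)$.
\end{proof}

\begin{remark}
Part (i) and Lemma~\ref{lem:subspace} show that, for $0<\eps\le1/2$, a single subspace of dimension $O(1/\eps)^d$ captures a $1-\eps$ fraction of $\|\cone_Q\|^2$ for every optimal cut $Q$. Exponential dependence on $d$ cannot be avoided in this statement.

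Indeed, \cite[Section 7]{DJRVZ} gives Cayley graphs over elementary Abelian $2$-groups in which $\lambda_2$ has multiplicity $N=2^{\Omega(d)}$. Each of the corresponding $N$ characters equals $2\cone_Q$ for a cut $Q$ of density $\lambda_2$, which is optimal. These vectors are orthogonal, so a subspace capturing half of the squared norm of each has dimension at least $N/2$.
\end{remark}

\subsection{The approximation algorithms}

\begin{proof}[Proof of Theorem~\ref{thm:tradeoff}]
Run Algorithm~\ref{alg:main} with $\eps=1/2$ and the given $B$. Also find the sparsest character cut, and return the better of the two cuts. This takes time $n^{O(1)}\cdot2^{O(B)}$.

Apply Theorem~\ref{thm:structure}(ii) with $\tau=128\,\psi(G)$. In the first case, Theorem~\ref{thm:enumeration} shows that Algorithm~\ref{alg:main} returns a cut of density at most $\frac32\psi(G)$. In the second case, the character cut has density $O(\log(2+d_*/\log B))\cdot\psi(G)$.

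For (i), take $B=\max\{2,n^\delta\}$, so that $d_*/\log B\le1/\delta$. For (ii), take $B=\max\{2,\log n\}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:scheme}]
Run Algorithm~\ref{alg:main} with $B=(64C/\eps)^d$, where $C$ is the constant of Theorem~\ref{thm:structure}. The algorithm uses only the adjacency matrix. By Theorem~\ref{thm:structure}(i), we have $\mrank_\tau(G)\le B$ for $\tau=64\,\psi(G)/\eps$. By Theorem~\ref{thm:enumeration}, the output has density at most $(1+\eps)\psi(G)$. Since $\eps\le1/2$, the running time is
\[
n^{O(1)}\cdot(1/\eps)^{O(B)}=n^{O(1)}\cdot\exp\{(1/\eps)^{O(d)}\}\,.\qedhere
\]
\end{proof}

\end{document}
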